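\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\newcommand{\Di}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Co}{\mathbb C}
\newcommand{\M}{\mathfrak M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem*{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}

\begin{document}

\title[Closed Ideals of $H^\infty$]{Closed Ideals of $H^\infty$: Synthesis at Trivial Points and Alling's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
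\keywords{Bounded holomorphic function, closed ideal, prime ideal, Gleason part, spectral synthesis, Banach-valued $\bar\partial$ equation}
\subjclass[2020]{Primary 46J20. Secondary 30H05, 46J15.}

\begin{abstract}
Let $I$ be a closed ideal of the algebra $H^\infty$ of bounded holomorphic functions on the unit disk. We prove that if the hull of $I$ contains no nontrivial Gleason part, then $I$ consists of all functions that vanish on the hull to the same orders as $I$. In particular, a closed ideal whose hull consists of trivial points is an intersection of maximal ideals, and a closed primary ideal at a trivial point is maximal. These results come from an estimate for the distance from a function to an arbitrary ideal, obtained by solving an $\ell^1$-valued $\bar\partial$ equation on a quasi-interpolating set. We also disprove Alling's conjecture that every nonmaximal closed prime ideal of $H^\infty$ is the ideal of a Gleason part.
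\end{abstract}

\maketitle

\section{Introduction}

Let $H^\infty$ denote the uniform algebra of bounded holomorphic functions in the unit disk $\Di$, let $\M$ be its maximal ideal space, and let $\hat f\in C(\M)$ be the Gelfand transform of $f\in H^\infty$. By Carleson's theorem \cite{C}, $\Di$ is dense in $\M$.

Hoffman \cite{H} attached to every $x\in\M$ a map $L_x:\Di\to\M$, with $L_x(0)=x$, whose image is the Gleason part $P(x)$ of $x$ and for which
\[
f_x:=\hat f\circ L_x\in H^\infty,\qquad f\in H^\infty .
\]
The map $L_x$ is either injective or constant. Accordingly, $x$ and its part are called \emph{nontrivial} or \emph{trivial}. The nontrivial points form an open set $\M_a\supset\Di$, and we put $\M_s:=\M\setminus\M_a$. Let $\ord_xf\in\{0,1,\dots,\infty\}$ be the order of the zero of $f_x$ at the origin. At a trivial point this order is $0$ or $\infty$. For an ideal $I\subset H^\infty$ we define its hull and its orders by
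\[
Z(I):=\{x\in\M:\hat g(x)=0\text{ for all }g\in I\},\qquad \ord_xI:=\min_{g\in I}\ord_xg .
\]

The closed ideals of the disk algebra are described by the Beurling--Rudin theorem \cite{R}. No such description is known for $H^\infty$. A basic question is which closed ideals can be recovered from their orders, that is, satisfy
\begin{equation}\label{e1.1}
I=\{f\in H^\infty:\ \ord_xf\ge\ord_xI\ \text{ for all }x\in\M\}.
\end{equation}
Gorkin, Izuchi and Mortini answered it for hulls without trivial points.

\begin{Theorem}[\cite{GIM}]
A closed ideal $I$ with $Z(I)\subset\M_a$ satisfies \eqref{e1.1}.
\end{Theorem}

If $Z(I)\subset\M_s$, then \eqref{e1.1} is the statement of spectral synthesis: $I$ is an intersection of maximal ideals. This is known when the hull lies in the Shilov boundary, which is a proper subset of $\M_s$; see \cite{M,GM2}. For the remaining trivial points the problem has, to our knowledge, been open even when the hull is a single point. Our first result solves it and contains both known cases.

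\begin{Th}\label{t1.1}
Every closed ideal $I\subset H^\infty$ whose hull contains no nontrivial Gleason part satisfies \eqref{e1.1}.
\end{Th}

Recall that an ideal is called \emph{primary} if its hull is one point.

\begin{Cor}\label{c1.2}
Let $I\subset H^\infty$ be a closed ideal.
\begin{itemize}
\item[(i)] If $Z(I)\subset\M_s$, then $I=\{f\in H^\infty:\hat f|_{Z(I)}=0\}$.
\item[(ii)] Suppose that $I$ is primary, $Z(I)=\{x\}$. If $x\in\M_s$, then $I$ is maximal. If $x\in\M_a$, then $I=\{f:\ord_xf\ge n\}$ for some integer $n\ge1$.
\end{itemize}
\end{Cor}

The simplest ideals not covered by Theorem \ref{t1.1} are
\[
\mathfrak p_x:=\{f\in H^\infty:\ \hat f|_{P(x)}=0\},\qquad x\in\M_a .
\]
They are closed, and they are prime by the identity theorem. For $x\in\Di$ we get the zero ideal. Alling \cite{A} conjectured that every nonmaximal closed prime ideal of $H^\infty$ is of this form. The conjecture was studied by Gorkin and Mortini \cite{GM1} and by Su\'arez \cite{S2}; we know of no earlier solution. Observe that $\mathfrak p_x$ is the intersection of the maximal ideals $\ker L_x(1/j)$, $j\ge2$. Our second result therefore refutes the conjecture.

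\begin{Th}\label{t1.3}
There is a closed prime ideal $\mathfrak p\subset H^\infty$ which is not the intersection of a finite or countable family of maximal ideals. In particular, $\mathfrak p$ is not maximal and differs from every $\mathfrak p_x$.
\end{Th}

\begin{Rem}
(1) The hypothesis of Theorem \ref{t1.1} cannot be omitted. Let $S$ be a nonconstant singular inner function. By Hurwitz's theorem each $S_x$ is zero-free or identically zero. Hence the distinct closed ideals $SH^\infty$ and $S^2H^\infty$ have the same orders.

(2) Theorem \ref{t1.3} shows that $H^\infty/\mathfrak p$ has no countable separating family of characters. So this integral domain cannot be realized as an algebra of holomorphic functions on any connected complex manifold.
\end{Rem}

We derive Theorem \ref{t1.1} from a distance estimate, valid for all ideals, which is stated in the next section. The proof of Theorem \ref{t1.3}, in Section 6, does not depend on it.

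\section{Main Result}

For an ideal $I\subset H^\infty$ let $B_I:=\{g\in I:\|g\|_\infty\le1\}$, and put
\[
\omega_I(x):=\sup_{g\in B_I}|\hat g(x)|,\quad x\in\M,\qquad
Z_\infty(I):=\{x\in\M_a:\ P(x)\subset Z(I)\}.
\]
Every $f\in I$ satisfies $|\hat f|\le\|f\|_\infty\,\omega_I$. The following theorem is a converse in which a size condition is needed only near $Z_\infty(I)$.

\begin{Th}\label{t2.1}
There is a numerical constant $C$ with the following property. Let $I\subset H^\infty$ be an ideal, and let $f\in H^\infty$ and $\kappa>0$ be such that
\begin{itemize}
\item[(i)] $\ord_xf\ge\ord_xI$ for all $x\in\M$;
\item[(ii)] $|\hat f|\le\kappa\,\omega_I$ on some open set $N\subset\M$ containing $Z_\infty(I)$.
\end{itemize}
Then $\dist(f,I)\le C\kappa$.
\end{Th}

\begin{Cor}\label{c2.2}
Let $I\subset H^\infty$ be a closed ideal, and let $\alpha:[0,1]\to[0,\infty)$ satisfy $\alpha(0)=0$ and $\alpha(t)=o(t)$ as $t\to0$. If $f\in H^\infty$ and $|\hat f|\le\alpha(\omega_I)$ on $\M$, then $f\in I$.
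\end{Cor}

For closures of finitely generated ideals, Corollary \ref{c2.2} is essentially a theorem of Bourgain \cite{Bo}. He also constructed $f,g_1,g_2$ with $|f|\le\max(|g_1|,|g_2|)$ such that $f$ is not in the closure of the ideal $(g_1,g_2)$. Thus $o(t)$ cannot be replaced by $O(t)$, and $\omega_I$ does not give a complete description of closed ideals.

\begin{Rem}
Our method comes from Brudnyi's proof of the Banach-valued Runge theorem \cite{Br3}. There a function is multiplied by a cut-off whose gradient lives on a quasi-interpolating set. The result is then corrected by solutions of Banach-valued $\db$ equations, with holomorphic weights divided out and multiplied back in. In formula \eqref{e4.5} below the weights are elements of $I$ and the Banach space is $\ell^1$. This makes the estimate independent of the number of weights. The pairing of $\ell^\infty$ data with $\ell^1$ solutions is familiar from Uchiyama's corona theorem \cite{U} and Jones's formula \cite{J}.

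The use of a contour whose Carleson constant does not depend on the level is due to Bourgain \cite{Bo}. What allows us to pass to arbitrary ideals is that such a contour stays in $\M_a$, while $\M_a$ is countably compact (Proposition \ref{p3.6}). This provides weights that are bounded below uniformly over all contours.
\end{Rem}

We use the following notation:
\[
\rho(z,w):=\Bigl|\frac{z-w}{1-\bar wz}\Bigr|,\qquad D(a,r):=\{z\in\Di:\rho(z,a)<r\},\qquad \db:=\frac{\partial}{\partial\bar z}.
\]
The closure of a set $S$ in $\M$ is written $\bar S$. For a sequence $\zeta=\{z_n\}\subset\Di$ we put $\delta(\zeta):=\inf_k\prod_{j\ne k}\rho(z_j,z_k)$. The sequence is interpolating exactly when $\delta(\zeta)>0$, and then $B_\zeta$ is its Blaschke product. The letter $C$ stands for numerical constants, which may change from line to line.

\section{Auxiliary results}

\subsection{Banach-valued $\db$ equations}
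An \emph{$\epsilon$-chain} of $K\subset\Di$, where $0<\epsilon<1$, is a maximal subset of $K$ whose points are at mutual $\rho$-distance at least $\epsilon$. The set $K$ is \emph{quasi-interpolating} if its chains are interpolating sequences. This does not depend on the choice of the chain or of $\epsilon$. By \cite[Prop.~3.4]{Br3},
\begin{equation}\label{e3.1}
K\text{ is quasi-interpolating}\iff\bar K\subset\M_a .
\end{equation}

\begin{Th}[{\cite[Thm.~1.1]{Br2}; see also \cite[Thm.~3.1]{Br3}}]\label{t3.1}
Let $K\subset\Di$ be measurable and quasi-interpolating, let $\zeta$ be a $\frac12$-chain of $K$, and let $X$ be a complex Banach space. For each bounded Bochner measurable $H:\Di\to X$ vanishing off $K$, there is a continuous $v:\Di\to X$ such that $\db v=H/(1-|z|^2)$ in the sense of distributions and
\[
\sup_{\Di}\|v\|_X\le C\max\Bigl\{1,\log\frac1{\delta(\zeta)}\Bigr\}\sup_{\Di}\|H\|_X .
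\]
\end{Th}

The next lemma rests on Su\'arez's theorem \cite{S1} that $\M_s$ is totally disconnected.

\begin{Lm}[{\cite{Br1}; see \cite[Lm.~3.2]{Br3}}]\label{l3.2}
Every finite open cover of $\M$ has a finite open refinement $(V_\nu)$ for which the sets $V_\nu\cap V_\mu$, $\nu\ne\mu$, are relatively compact in $\M_a$, and for which there is a smooth partition of unity $(\sigma_\nu)$ on $\Di$ with $\overline{\supp\sigma_\nu}\subset V_\nu$ and $(1-|z|^2)\db\sigma_\nu$ bounded.
\end{Lm}

We need a special case of \cite[Thm.~1.9]{Br1}, whose short proof we include.

\begin{Prop}\label{p3.3}
Let $h,g_1,\dots,g_n\in H^\infty$, $\tau>0$ and $W:=\{z\in\Di:\max_i|g_i(z)|<\tau\}$. If $h=\sum g_iu_i$ on $W$ with $u_i$ bounded and holomorphic on $W$, then $h$ belongs to the ideal of $H^\infty$ generated by $g_1,\dots,g_n$.
\end{Prop}

\begin{proof}
Apply Lemma \ref{l3.2} to the cover formed by $U_0:=\{\max_i|\hat g_i|<\tau\}$ and $U_j:=\{|\hat g_j|>\tau/2\}$, $1\le j\le n$. Choose $j(\nu)$ with $V_\nu\subset U_{j(\nu)}$. On $V_\nu\cap\Di$ put $u_{\nu i}:=u_i$ if $j(\nu)=0$, and $u_{\nu i}:=\delta_{ij}h/g_j$ if $j(\nu)=j\ge1$. The functions $a_i:=\sum_\nu\sigma_\nu u_{\nu i}$ are smooth and bounded, and $\sum g_ia_i=h$. Hence $\sum g_i\db a_i=0$.

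Each $(1-|z|^2)\db a_i$ is bounded and vanishes outside the union of the sets $V_\nu\cap V_\mu\cap\Di$, $\nu\ne\mu$. This union is quasi-interpolating by \eqref{e3.1}. Also $a_i=u_i$, and so $\db a_i=0$, where $\max_j|g_j|<\tau/2$. Theorem \ref{t3.1} therefore gives bounded continuous $b_{ij}$ with
\[
\db b_{ij}=\frac{\bar g_j\,\db a_i}{\sum_l|g_l|^2}.
\]
The functions $c_i:=a_i-\sum_jg_j(b_{ij}-b_{ji})$ satisfy $\db c_i=0$ and $\sum g_ic_i=h$.
\end{proof}

\subsection{Structure of $\M_a$}
We recall the following facts from \cite{H} and \cite[Ch.~X]{Ga}.

For $z\in\Di$ one has $L_z(w)=(w+z)/(1+\bar zw)$. For each $f\in H^\infty$ the map $x\mapsto f_x$ is continuous on $\M$ with respect to uniform convergence on compact subsets of $\Di$. Consequently $(x,w)\mapsto L_x(w)$ is continuous on $\M\times\Di$. If $y=L_x(a)$, then $L_y$ is the composite of $L_x$ with an automorphism of $\Di$ taking $0$ to $a$. Hence $\ord_yf$ is the order of $f_x$ at $a$. Finally, a point is nontrivial if and only if it lies in the closure of an interpolating sequence.

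\begin{Lm}[{\cite[Ch.~X, Lm.~1.4]{Ga}}]\label{l3.4}
Let $0<\lambda<1$ and $\delta(\zeta)\ge\delta>2\lambda/(1+\lambda^2)$. If $\rho(z,a)\ge\lambda$ for all $a\in\zeta$, then
$|B_\zeta(z)|\ge\lambda(\delta-\lambda)/(1-\lambda\delta)$.
\end{Lm}

\begin{Lm}[{\cite[Ch.~X, Cor.~1.6]{Ga}}]\label{l3.5}
An interpolating sequence $\zeta$ with more than one point splits into two sequences $\zeta',\zeta''$ with $\delta(\zeta'),\delta(\zeta'')\ge\delta(\zeta)^{1/2}$.
\end{Lm}

For related results on sequences in $\M$, see \cite{AG,I}.

\begin{Prop}\label{p3.6}
Every sequence $(x_n)$ in $\M_a$ has a cluster point in $\M_a$.
\end{Prop}

\begin{proof}
Assume the contrary. Then a compact subset of $\M_a$ contains $x_n$ for only finitely many $n$. Put $\lambda_k:=1-2^{-k-1}$. By Lemma \ref{l3.4} there is $\delta_k\in(\frac12,1)$ such that, whenever $\delta(\zeta)\ge\delta_k$, we have $|B_\zeta|\ge1-2^{-k}$ at all points whose distance from $\zeta$ is at least $\lambda_k$.

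We choose indices $n_1<n_2<\cdots$ and interpolating sequences $\zeta_k$ by induction. The set
\[
Q_k:=\{L_x(w):\ x\in\bar\zeta_1\cup\dots\cup\bar\zeta_{k-1},\ |w|\le\lambda_k\}
\]
is a compact subset of $\M_a$ (empty for $k=1$). Take $n_k>n_{k-1}$ with $x_{n_k}\notin Q_k$, and an interpolating sequence whose closure contains $x_{n_k}$. Discard its points lying in $Q_k$. Then apply Lemma \ref{l3.5} finitely many times, always keeping a piece whose closure contains $x_{n_k}$. This gives $\zeta_k$ with
\[
x_{n_k}\in\bar\zeta_k,\qquad \zeta_k\cap Q_k=\emptyset,\qquad \delta(\zeta_k)\ge\delta_k .
\]

For $j\ne k$ the distance between $\zeta_j$ and $\zeta_k$ is at least $\lambda_{\max(j,k)}\ge\lambda_j$. So $|B_{\zeta_j}|\ge1-2^{-j}$ on $\zeta_k$, and
\[
\delta\Bigl(\bigcup_k\zeta_k\Bigr)\ge\frac12\prod_{j\ge1}(1-2^{-j})>0 .
\]
The closure of $\bigcup\zeta_k$ is thus a compact subset of $\M_a$ containing every $x_{n_k}$, a contradiction.
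\end{proof}

\subsection{A dyadic contour}
The letter $J$ denotes half-open dyadic arcs of the unit circle $\T$, including $\T$ itself. Length is normalized by $|\T|=1$. With $\xi_J$ the midpoint of $J$, put
\[
T_J:=\{r\xi:\ \xi\in J,\ 1-|J|\le r<1-|J|/2\},\qquad z_J:=(1-|J|)\xi_J .
\]
The sets $T_J$ form a locally finite partition of $\Di$, and the points $z_J$ are uniformly separated with respect to $\rho$. Distinct arcs $J,J'$ are \emph{neighbours} if $\bar T_J\cap\bar T_{J'}\ne\emptyset$. In that case the closures of the arcs meet, and their lengths differ by a factor of at most $2$.

Fix numerical constants $\frac12<r_1<r_2<r_3<1$ such that, with $D_J:=D(z_J,r_2)$,
\[
\bar T_J\subset D(z_J,r_1),\qquad D_{J'}\subset D(z_J,r_3)\quad\text{for all neighbours }J'\text{ of }J.
\]
Each point of $\Di$ has a neighbourhood meeting at most $C$ of the disks $D_J$.

For a family $\cF$ of dyadic arcs let
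\[
\|\cF\|:=\sup_J\frac1{|J|}\sum_{J'\in\cF,\ J'\subset J}|J'| .
\]
By \cite[Ch.~VI, Lm.~3.3]{Ga},
\begin{equation}\label{e3.2}
C^{-1}\|\cF\|\le\sup_{z\in\Di}\sum_{J\in\cF}\bigl(1-\rho(z,z_J)^2\bigr)\le C\|\cF\| .
\end{equation}
We also use that $1-\rho(z,a)^2$ changes by at most a numerical factor when either variable moves a $\rho$-distance less than $r_3$.

\begin{Lm}\label{l3.7}
We have $\|\cF\|<\infty$ if and only if the closure of $\{z_J:J\in\cF\}$ lies in $\M_a$. In this case $K:=\bigcup_{J\in\cF}D_J$ is quasi-interpolating, and the solution in Theorem \ref{t3.1} can be chosen with $\sup\|v\|_X\le C\|\cF\|\sup\|H\|_X$.
\end{Lm}

\begin{proof}
The points $z_J$ are separated. By \eqref{e3.2}, they form an interpolating sequence exactly when $\|\cF\|<\infty$, so the first claim follows from \eqref{e3.1}. Let $\zeta$ be a $\frac12$-chain of $K$. Each $D_J$ contains at most $C$ points of $\zeta$, and $\log(1/t)\le C(1-t^2)$ for $\frac12\le t\le1$. Hence \eqref{e3.2} gives $\log(1/\delta(\zeta))\le C\|\cF\|$. It remains to note that $\|\cF\|\ge1$ unless $\cF$ is empty.
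\end{proof}

The following is a dyadic form of the contour construction of \cite{C,Bo}.

\begin{Lm}\label{l3.8}
Let $\|f\|_\infty\le1$ and $0<\varepsilon<\frac12$, and put $m(J):=\sup_{D_J}|f|$. There are $\varepsilon'\in(0,\varepsilon)$ and a family $\cA$ of dyadic arcs such that
\begin{itemize}
\item[(a)] $m(J)<\varepsilon$ for $J\in\cA$, and $m(J)\ge\varepsilon'$ for $J\notin\cA$;
\item[(b)] the family $\cB$ of arcs in $\cA$ that have a neighbour outside $\cA$ satisfies $\|\cB\|\le C$.
\end{itemize}
\end{Lm}

\begin{proof}
We first choose $\varepsilon'$. Suppose $m(J)\ge\varepsilon$, and let $\cF$ be a finite family of disjoint subarcs $J'$ of $J$ with $m(J')<\varepsilon'$. Put
\[
p(z):=\sum_{J'\in\cF}\min\Bigl\{\log\frac1{\rho(z,z_{J'})},\ \log2\Bigr\}.
\]
Each term is comparable with $1-\rho(z,z_{J'})^2$. Since $\|\cF\|\le1$, we get $p\le C$ on $\Di$. On $D_J$ we have $p\ge C^{-1}\sum_{\cF}|J'|/|J|$.

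The function $p$ vanishes on $\T$ and is harmonic outside the disks $\{\rho(\cdot,z_{J'})\le\frac12\}$. On these disks $|f|<\varepsilon'$. The minimum principle for the nonnegative superharmonic function $\log(1/|f|)$ gives
\[
\log\frac1{|f|}\ge C^{-1}p\,\log\frac1{\varepsilon'}\quad\text{on }\Di .
\]
Evaluate this at a point of $D_J$ where $|f|\ge\varepsilon^2$. If $\varepsilon'$ is a sufficiently high power of $\varepsilon$, we obtain
\begin{equation}\label{e3.3}
\sum_{J'\in\cF}|J'|\le\tfrac12|J| .
\end{equation}
The same bound then holds for infinite families.

Define $\cA$ recursively. Let $\T\in\cA$ if and only if $m(\T)<\varepsilon'$. A child $J$ of an arc in $\cA$ belongs to $\cA$ if and only if $m(J)<\varepsilon$. A child $J$ of an arc outside $\cA$ belongs to $\cA$ if and only if $m(J)<\varepsilon'$. Then (a) holds.

Let $\mathcal S$ be the family of arcs $J\ne\T$ such that exactly one of $J$ and its parent is in $\cA$. Along a nested chain, consecutive members of $\mathcal S$ lie alternately in and outside $\cA$. Those outside $\cA$ have $m\ge\varepsilon$, and those in $\cA$ have $m<\varepsilon'$. By \eqref{e3.3}, the total length of the members of $\mathcal S$ inside a given one is at least halved every two generations. Hence $\|\mathcal S\|\le4$.

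Let $\mathcal E$ consist of the arcs that are contained in some $S\in\mathcal S$ and share an endpoint with it. Fix an arc $J_0$. Each $S\subset J_0$ contributes arcs of total length at most $3|S|$. A subarc of $J_0$ that comes from some $S\supsetneq J_0$ shares an endpoint with $J_0$. Therefore $\|\mathcal E\|\le15$.

Now let $J,J'$ be neighbours, exactly one of which is in $\cA$. Let $S$ and $S'$ be the smallest members of $\mathcal S\cup\{\T\}$ containing $J$ and $J'$, respectively. Then $S\ne S'$, and by symmetry we may assume $|S|\le|S'|$. It follows that $J'\not\subset S$, since otherwise $S'\subset S$. In particular $S\ne\T$. If $J'\supsetneq S$, then $J=S$. If $J'\cap S=\emptyset$, then $J$ shares an endpoint with $S$. In both cases $J\in\mathcal E$. So each arc of $\cB$ lies in $\mathcal E$ or has a neighbour in $\mathcal E$, and (b) follows from \eqref{e3.2}.
\end{proof}

\subsection{Radial cut-offs}
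Call a smooth function $\phi:[0,1)\to[0,1]$ \emph{admissible} if
\[
\phi(0)=1,\qquad \phi(r_2)=0,\qquad \supp\phi'\subset(r_1,r_2),\qquad |\phi'|\le\frac2{r_2-r_1}.
\]
We write $S(\phi)$ for the compact set $\{w:|w|\in\supp\phi'\}$.

\begin{Lm}\label{l3.9}
For every nonzero $u\in H^\infty$ there is an admissible $\phi$ such that $u$ has no zeros on $S(\phi)$. Moreover, for each $c>0$ there is $c'>0$ with the following property: if $\|u\|_\infty\le1$ and $\max_{|w|\le r_2}|u(w)|\ge c$, then $\phi$ can be chosen so that $|u|\ge c'$ on $S(\phi)$.
\end{Lm}

\begin{proof}
Only finitely many circles $|w|=r$ with $r_1<r<r_2$ contain a zero of $u$. Take a smooth $\theta:[0,1]\to[0,1]$, compactly supported in the set of the other radii in $(r_1,r_2)$, with $\int\theta\ge(r_2-r_1)/2$. Put $\phi(t):=\int_t^1\theta\big/\int_0^1\theta$.

The same $\phi$ serves, with a common lower bound, for all functions close to $u$ on $\{|w|\le r_2\}$. The second claim follows because the functions in question form a compact family, by Montel's theorem.
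\end{proof}

\section{Proof of Theorem \ref{t2.1}}

Rescaling $f$ and $\kappa$, we may assume that $\|f\|_\infty\le1$.

\subsection{Choice of the contour}
The set
\[
N^\circ:=\{x\in\M:\ L_x(w)\in N\text{ for all }|w|\le r_2\}
\]
is open. It contains $Z_\infty(I)$, because $Z_\infty(I)$ is a union of Gleason parts. The function
\[
\omega^*(x):=\sup_{g\in B_I}\ \max_{|w|\le r_2}|g_x(w)|
\]
is lower semicontinuous on $\M$, and its zero set in $\M_a$ is $Z_\infty(I)$. We claim that for some $c>0$,
\begin{equation}\label{e4.1}
\omega^*>c\quad\text{on }\M_a\setminus N^\circ .
\end{equation}
Otherwise there are $x_n\in\M_a\setminus N^\circ$ with $\omega^*(x_n)\to0$. By Proposition \ref{p3.6} they have a cluster point $x\in\M_a$. Then $x\notin N^\circ$ and $\omega^*(x)=0$, which is impossible.

Let $c'$ correspond to $c$ as in Lemma \ref{l3.9}. Fix
\[
0<\varepsilon<\min\{\tfrac12,\ \kappa,\ \kappa c'\},
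\]
and let $\varepsilon'$, $\cA$, $\cB$ be given by Lemma \ref{l3.8}. If $\cA$ contains all arcs, then $\|f\|_\infty\le\kappa$ and there is nothing to prove. So we assume that it does not.

The compact set
\[
E:=\Bigl\{x\in\M:\ \max_{|w|\le r_3}|f_x(w)|\ge\varepsilon'\Bigr\}
\]
contains $z_J$ whenever $J\notin\cA$ or $J\in\cB$. For $x\in E$ we have $\ord_xf<\infty$. Hence, by hypothesis (i),
\begin{equation}\label{e4.2}
\text{for each }x\in E\text{ there is }g\in B_I\text{ with }g_x\not\equiv0 .
\end{equation}

\subsection{Choice of the weights}

\begin{Lm}\label{l4.1}
There are a nonempty finite set $G\subset B_I$, a number $\tau>0$, a family $\cC$ disjoint from $\cA$ with $\|\cC\|<\infty$, and admissible functions $\phi_J$, $J\in\cB\cup\cC$, with the following properties. Put $\gamma:=\max_{g\in G}|g|$ and $S_J:=L_{z_J}(S(\phi_J))$. Then
\begin{itemize}
\item[(a)] $\gamma\ge\tau$ on $S_J$ for $J\in\cB\cup\cC$;
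\item[(b)] $|f|\le2\kappa\gamma$ on $S_J$ for $J\in\cB$;
\item[(c)] $\gamma\ge\tau$ on $D_J$ for $J\notin\cA\cup\cC$.
\end{itemize}
\end{Lm}

\begin{proof}
We treat $\cB$ first. Let $x$ belong to the closure of $\{z_J:J\in\cB\}$. Then $x\in E$, and $x\in\M_a$ by Lemma \ref{l3.7}. Also $|f_x(w)|\le\varepsilon$ for $|w|\le r_2$. We show that there are an admissible $\phi$ and a finite set $G_x\subset B_I$ such that
\begin{equation}\label{e4.3}
|f_x|<2\kappa\max_{g\in G_x}|g_x|\quad\text{on }S(\phi).
\end{equation}

If $x\notin N^\circ$, then \eqref{e4.1} and Lemma \ref{l3.9} give $g\in B_I$ and $\phi$ with $|g_x|\ge c'$ on $S(\phi)$. Since $\varepsilon<\kappa c'$, we may take $G_x=\{g\}$.

If $x\in N^\circ$, choose $\phi$ so that $f_x$ has no zeros on $S(\phi)$. For $w\in S(\phi)$, hypothesis (ii) gives $0<|f_x(w)|\le\kappa\,\omega_I(L_x(w))$. So $|f_x(w)|<2\kappa|g_x(w)|$ for some $g\in B_I$. By compactness of $S(\phi)$, finitely many such $g$ suffice.

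The inequality \eqref{e4.3} is strict on a compact set. It therefore persists when $x$ is replaced by any $y$ in a neighbourhood of $x$, with the same $\phi$ and $G_x$, and with its right-hand side bounded away from zero. Finitely many of these neighbourhoods cover the closure of $\{z_J:J\in\cB\}$. Give each $J\in\cB$ the function $\phi$ of a neighbourhood containing $z_J$, and put the corresponding sets $G_x$ into $G$. This yields (b), and also (a) for $J\in\cB$ if $\tau$ is small.

Next let $x\in E$, and take $g$ as in \eqref{e4.2}. If $x\in\M_s$, then $g_x$ is a nonzero constant. So $x$ has a neighbourhood $V_x$ such that $|g_y(w)|$ is bounded away from zero for $y\in V_x$ and $|w|\le r_2$. If $x\in\M_a$, choose an admissible $\phi$ such that $g_x$ has no zeros on $S(\phi)$. Then $x$ has a neighbourhood $V_x$ with $\bar V_x\subset\M_a$ such that $|g_y(w)|$ is bounded away from zero for $y\in V_x$ and $w\in S(\phi)$.

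Cover $E$ by finitely many $V_x$, and add the corresponding functions $g$ to $G$. Let $\cC$ consist of those $J\notin\cA$ for which $z_J$ lies in a selected $V_x$ with $x\in\M_a$. For such $J$ let $\phi_J$ be the function $\phi$ of that neighbourhood. Lemma \ref{l3.7} shows that $\|\cC\|<\infty$. After decreasing $\tau$ we obtain (a) and (c).
\end{proof}

The objects of Lemma \ref{l4.1} are now fixed. Let $\eta>0$ be arbitrary.

\begin{Lm}\label{l4.2}
There are a finite set $G'\subset I$ and, for $J\in\cC$ and $g\in G'$, holomorphic functions $q_{J,g}$ and $e_J$ on $D_J$ such that the $q_{J,g}$ are uniformly bounded and
\[
f=\sum_{g\in G'}g\,q_{J,g}+e_J,\qquad |e_J|\le\eta\quad\text{on }D_J .
\]
\end{Lm}

\begin{proof}
Let $x$ belong to the closure of $\{z_J:J\in\cC\}$, which lies in $E\cap\M_a$. Let $\mathcal O$ be the ring of functions holomorphic near $\{|w|\le r_2\}$. It is a principal ideal domain. By \eqref{e4.2}, the functions $g_x$, $g\in I$, generate a nonzero ideal of $\mathcal O$. A generator of this ideal vanishes at each point $a$ of the closed disk to order exactly $\ord_{L_x(a)}I$. By hypothesis (i) it divides $f_x$. Hence
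\[
f_x=\sum_{g\in G'_x}g_x\,q_g
\]
for a finite set $G'_x\subset I$ and some $q_g\in\mathcal O$.

For all $y$ in a neighbourhood of $x$ we have $|f_y-\sum g_yq_g|\le\eta$ on $\{|w|\le r_2\}$. Select finitely many of these neighbourhoods covering the closure of $\{z_J:J\in\cC\}$, and let $G'$ be the union of their sets $G'_x$. For $J\in\cC$, pick one neighbourhood containing $z_J$. Put $q_{J,g}:=q_g\circ L_{z_J}^{-1}$ for $g\in G'_x$, and $q_{J,g}:=0$ for the other $g\in G'$.
\end{proof}

\subsection{Construction of the correcting function}
For $J\in\cB\cup\cC$ put $\chi_J(z):=\phi_J(\rho(z,z_J))$. This function equals $1$ near $\bar T_J$, has compact support in $D_J$, is locally constant off $S_J$, and satisfies $(1-|z|^2)|\db\chi_J|\le C$. Let $\Omega:=\bigcup_{J\in\cA}T_J$, and define
\[
\chi:=1\quad\text{on }\Omega,\qquad \chi:=1-\prod_{J\in\cB}(1-\chi_J)\quad\text{on }\Di\setminus\Omega .
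\]
A boundary point of $\Omega$ in $\Di$ belongs to $\bar T_J$ for some $J\in\cB$, so $\chi=1$ near it. Thus $\chi$ is smooth, and it is locally constant off $\bigcup_{J\in\cB}S_J$. By Lemma \ref{l3.8}(a), $|f|<\varepsilon$ wherever $\chi\ne0$.

Enumerate $\cC$, write $\prec$ for the resulting order, and put
\[
\psi_J:=(1-\chi)\,\chi_J\prod_{J'\in\cC,\ J'\prec J}(1-\chi_{J'}),\quad J\in\cC,\qquad
\psi:=(1-\chi)\prod_{J\in\cC}(1-\chi_J).
\]
These functions are smooth and nonnegative, and $\chi+\psi+\sum_{J\in\cC}\psi_J=1$. Since the disks $D_J$ have bounded overlap,
\[
(1-|z|^2)\Bigl(|\db\chi|+\sum_{J\in\cC}|\db\psi_J|\Bigr)\le C .
\]
Let $W:=\{z\in\Di:\gamma(z)<\tau\}$. By Lemma \ref{l4.1}(a), the functions $\chi$ and $\psi_J$ are locally constant on $W$. The function $\psi$ vanishes on $T_J$ for $J\in\cA\cup\cC$. So $\psi=0$ on $W$, by Lemma \ref{l4.1}(c).

Consider the smooth function
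\[
k_0:=\chi f+\sum_{J\in\cC}\psi_Je_J,\qquad |k_0|\le\varepsilon+\eta .
\]
We have $\db k_0=h_1+h_2$, where $h_1:=f\,\db\chi$ and $h_2:=\sum_{J\in\cC}e_J\,\db\psi_J$. Both functions vanish on $W$. Moreover, $h_1$ vanishes off $\bigcup_{\cB}D_J$ and $h_2$ vanishes off $\bigcup_{\cC}D_J$. Lemmas \ref{l4.1} and \ref{l4.2} give
\begin{equation}\label{e4.4}
(1-|z|^2)|h_1|\le C\kappa\gamma,\qquad (1-|z|^2)|h_2|\le C\eta\gamma/\tau .
\end{equation}

Partition $\Di\setminus W$ into Borel sets $Y_g$, $g\in G$, with $|g|=\gamma$ on $Y_g$. For $i=1,2$ define $H_i:\Di\to\ell^1(G)$ by taking its $g$-th coordinate to be $(1-|z|^2)h_i/g$ on $Y_g$ and $0$ elsewhere. At each point at most one coordinate is nonzero. So \eqref{e4.4} shows that
\[
\|H_1\|_{\ell^1(G)}\le C\kappa,\qquad \|H_2\|_{\ell^1(G)}\le C\eta/\tau .
\]
Apply Theorem \ref{t3.1} and Lemma \ref{l3.7} with $X=\ell^1(G)$, once to $H_1$ and $\cB$ and once to $H_2$ and $\cC$. Adding the two solutions, and using $\|\cB\|\le C$, we obtain continuous functions $v_g$, $g\in G$, that are holomorphic on $W$ and satisfy
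\[
\sum_{g\in G}g\,\db v_g=\db k_0,\qquad \sum_{g\in G}|v_g|\le C\kappa+C\|\cC\|\eta/\tau .
\]
The required function is
\begin{equation}\label{e4.5}
k:=\chi f+\sum_{J\in\cC}\psi_Je_J-\sum_{g\in G}g\,v_g .
\end{equation}

\subsection{End of the proof}
The function $k$ is continuous and $\db k=0$, so $k$ is holomorphic. Since $\|g\|_\infty\le1$ for $g\in G$,
\begin{equation}\label{e4.6}
\|k\|_\infty\le\varepsilon+\eta+C\kappa+C\|\cC\|\eta/\tau .
\end{equation}
On $W$, where $\psi=0$, Lemma \ref{l4.2} gives
\[
f-k=\sum_{J\in\cC}\psi_J(f-e_J)+\sum_{g\in G}g\,v_g
=\sum_{g\in G'}g\sum_{J\in\cC}\psi_Jq_{J,g}+\sum_{g\in G}g\,v_g .
\]
The coefficients $\sum_J\psi_Jq_{J,g}$ and $v_g$ are bounded and holomorphic on $W$. The set $W$ contains $\{z\in\Di:\max_{g\in G\cup G'}|g(z)|<\tau\}$. Hence Proposition \ref{p3.3} shows that $f-k\in I$.

Thus $\dist(f,I)$ is at most the right-hand side of \eqref{e4.6}. Neither $\cC$ nor $\tau$ depends on $\eta$, and $\varepsilon<\kappa$. Letting $\eta\to0$, we obtain $\dist(f,I)\le C\kappa$. This proves Theorem \ref{t2.1}.\qed

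\section{Proofs of Theorem \ref{t1.1} and Corollaries \ref{c1.2} and \ref{c2.2}}

\subsection{Proof of Theorem \ref{t1.1}}
The ideal $I$ is contained in the right-hand side of \eqref{e1.1} by definition. Let $f$ belong to that side. Since $Z_\infty(I)=\emptyset$, Theorem \ref{t2.1} applies with $N=\emptyset$ and any $\kappa>0$. Hence $\dist(f,I)=0$, and $f\in I$ because $I$ is closed.\qed

\subsection{Proof of Corollary \ref{c1.2}}
In both parts the hull contains no nontrivial Gleason part, so \eqref{e1.1} holds. The condition in \eqref{e1.1} is void at points outside $Z(I)$. At a trivial point $x\in Z(I)$ it says that $\hat f(x)=0$. This proves (i) and the first claim of (ii). If $Z(I)=\{x\}\subset\M_a$, then $P(x)\not\subset Z(I)$, so $n:=\ord_xI$ is finite. This proves the second claim.\qed

\subsection{Proof of Corollary \ref{c2.2}}
Since $f$ is bounded and $\alpha(t)\le t$ for small $t$, we have $|\hat f|\le M\omega_I$ for some $M$. If $\ord_xI\ge n$, the Schwarz lemma gives $\omega_I(L_x(w))\le|w|^n$, and therefore $\ord_xf\ge n$. So hypothesis (i) of Theorem \ref{t2.1} holds.

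Given $\kappa>0$, choose $t_0>0$ with $\alpha(t)\le\kappa t$ for $t\le t_0$. The open set $N:=\{|\hat f|<\kappa t_0\}$ contains $Z(I)$. Considering separately the points where $\omega_I\le t_0$ and where $\omega_I>t_0$, we see that $|\hat f|\le\kappa\,\omega_I$ on $N$. Hence $\dist(f,I)\le C\kappa$ for every $\kappa>0$.\qed

\section{Proof of Theorem \ref{t1.3}}

\subsection{An invariant subset of $\beta\Z$}
Let $\beta\Z$ be the Stone--\v Cech compactification of $\Z$, and write $p\mapsto p+k$ for the extension of translation by $k\in\Z$. The closures $[A]$ of the sets $A\subset\Z$ are clopen and form a base of its topology. A nonempty compact space with an action of $\Z$ is called \emph{irreducible} if it is not the union of two proper closed invariant subsets.

\begin{Lm}\label{l6.1}
There is a closed invariant set $Q\subset\beta\Z$ that is irreducible and not separable.
\end{Lm}

\begin{proof}
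Let $\mathbb B$ be the Boolean algebra of Lebesgue measurable subsets of $\T$ modulo null sets, and let $Y$ be its Stone space. An irrational rotation induces a homeomorphism $R$ of $Y$.

The space $Y$ is irreducible. Indeed, every nonempty open subset of $Y$ contains a clopen set that represents a set of positive measure. By ergodicity of the rotation, any two nonempty open invariant sets therefore meet.

The space $Y$ is not separable. Given ultrafilters $y_1,y_2,\dots\in Y$, choose in $y_j$ a set of normalized measure less than $2^{-j-1}$. The complement of the union of these sets has positive measure. It defines a nonempty clopen subset of $Y$ that contains no $y_j$.

Now $Y$ is a closed subset of the cube $\Xi:=\{0,1\}^{\mathbb B}$. As $\mathbb B$ has the cardinality of the continuum, $\Xi$ has a countable dense subset $\Delta$, by the Hewitt--Marczewski--Pondiczery theorem \cite[Thm.~2.3.15]{E}. Choose a two-sided sequence $\xi\in\Delta^{\Z}$ in which every finite word over $\Delta$ occurs. The orbit of $\xi$ under the shift $\sigma$ is dense in $\Xi^{\Z}$. So $n\mapsto\sigma^n\xi$ extends to a continuous equivariant surjection $\pi:\beta\Z\to\Xi^{\Z}$. The map $y\mapsto(R^ky)_{k\in\Z}$ identifies $Y$ with a closed invariant subset of $\Xi^{\Z}$.

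Consider the closed invariant subsets of $\beta\Z$ whose image under $\pi$ equals $Y$. The set $\pi^{-1}(Y)$ is one of them. By compactness, the intersection of a chain of such sets is again one. Zorn's lemma gives a minimal such set $Q$. It is not separable, because its continuous image $Y$ is not. Suppose that $Q=Q_1\cup Q_2$ with $Q_1,Q_2$ closed and invariant. Since $Y$ is irreducible, $\pi(Q_i)=Y$ for some $i$, and then $Q_i=Q$ by minimality.
\end{proof}

\subsection{The prime ideal}
By a conformal map we regard $H^\infty$ as the algebra of bounded holomorphic functions on the strip $\Sigma:=\{s\in\Co:|\operatorname{Im}s|<1\}$, so that $\Sigma$ is dense in $\M$. Let $f\in H^\infty$. By Montel's theorem, the map $n\mapsto f(\cdot+n)$ extends to a map $p\mapsto f^p$ from $\beta\Z$ to $H^\infty$ that is continuous for locally uniform convergence. For each $p$, the map $f\mapsto f^p$ is a contractive unital homomorphism, and $f^{p+k}(s)=f^p(s+k)$. With $Q$ as in Lemma \ref{l6.1}, put
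\[
\mathfrak p:=\{f\in H^\infty:\ f^p\equiv0\ \text{ for all }p\in Q\}.
\]
This is a proper closed ideal.

For $f\in H^\infty$ the set $Q_f:=\{p\in Q:f^p\equiv0\}$ is closed and invariant. If $fg\in\mathfrak p$, then $Q=Q_f\cup Q_g$ by the identity theorem. Since $Q$ is irreducible, $f$ or $g$ lies in $\mathfrak p$. Thus $\mathfrak p$ is prime.

\subsection{End of the proof}
Let $\theta(s):=1/(4+s^2)$. For $|\operatorname{Im}s|\le1$ we have $\operatorname{Re}(4+s^2)\ge3+(\operatorname{Re}s)^2$. Hence on the closed strip
\begin{equation}\label{e6.1}
\operatorname{Re}\theta(s)>0,\qquad |\theta(s)|\le\frac1{3+(\operatorname{Re}s)^2}.
\end{equation}
For $A\subset\Z$ the function $F_A(s):=\sum_{n\in A}\theta(s-n)$ therefore belongs to $H^\infty$, and
\[
F_A^p(s)=\sum_{k:\ p+k\in[A]}\theta(s-k),\qquad p\in\beta\Z .
\]
By \eqref{e6.1} and the invariance of $Q$,
\begin{equation}\label{e6.2}
F_A\in\mathfrak p\iff[A]\cap Q=\emptyset .
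\end{equation}

Let $y\in\M$. Take a net in $\Sigma$ converging to $y$, and write its terms as $n_\nu+t_\nu$ with $n_\nu\in\Z$ and $0\le\operatorname{Re}t_\nu<1$. Passing to a subnet, we may assume that $n_\nu$ converges to a point $q(y)\in\beta\Z$ and that $t_\nu$ converges to a point $t$ of the closed strip. The bound in \eqref{e6.1} justifies passage to the limit term by term, so for every $A\subset\Z$,
\[
\hat F_A(y)=\sum_{k:\ q(y)+k\in[A]}\theta(t-k).
\]
All terms have positive real part. Hence
\begin{equation}\label{e6.3}
\hat F_A(y)=0\iff[A]\cap(q(y)+\Z)=\emptyset .
\end{equation}
If $q(y)\notin Q$, choose $A$ with $q(y)\in[A]$ and $[A]\cap Q=\emptyset$. Then $F_A\in\mathfrak p$ and $\hat F_A(y)\ne0$. This shows that $q(y)\in Q$ for every $y\in Z(\mathfrak p)$.

Suppose finally that $\mathfrak p=\bigcap_j\ker y_j$ for a finite or countable family of points $y_j\in\M$. These points lie in $Z(\mathfrak p)$, so $\bigcup_j(q(y_j)+\Z)$ is a countable subset of $Q$. Since $Q$ is not separable, some $[A]$ meets $Q$ and misses this subset. By \eqref{e6.3}, $F_A$ lies in every $\ker y_j$. By \eqref{e6.2}, $F_A\notin\mathfrak p$. This contradiction proves Theorem \ref{t1.3}.\qed

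\begin{thebibliography}{GM2}

\bibitem[A]{A} N.~L.~Alling, Aufgabe 2.3, Jahresber. Deutsch. Math.-Verein. {\bf 73} (1971/72).

\bibitem[AG]{AG} S.~Axler and P.~Gorkin, Sequences in the maximal ideal space of $H^\infty$, Proc. Amer. Math. Soc. {\bf 108} (1990), 731--740.

\bibitem[Bo]{Bo} J.~Bourgain, On finitely generated closed ideals in $H^\infty(D)$, Ann. Inst. Fourier {\bf 35} (1985), no.~4, 163--174.

\bibitem[Br1]{Br1} A.~Brudnyi, Banach-valued holomorphic functions on the maximal ideal space of $H^\infty$, Invent. Math. {\bf 193} (2013), 187--227; arXiv:1103.2347.

\bibitem[Br2]{Br2} A.~Brudnyi, $L^\infty$ estimates for the Banach-valued $\bar\partial$-problem in a disk; quoted here from \cite{Br3}.

\bibitem[Br3]{Br3} A.~Brudnyi, Runge-type approximation theorem for Banach-valued $H^\infty$ functions on a polydisk, arXiv:2401.17614.

\bibitem[C]{C} L.~Carleson, Interpolations by bounded analytic functions and the corona problem, Ann. of Math. {\bf 76} (1962), 547--559.

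\bibitem[E]{E} R.~Engelking, General Topology, Heldermann, Berlin, 1989.

\bibitem[Ga]{Ga} J.~B.~Garnett, Bounded Analytic Functions, Academic Press, New York, 1981.

\bibitem[GIM]{GIM} P.~Gorkin, K.~Izuchi and R.~Mortini, Higher order hulls in $H^\infty$, II, J. Funct. Anal. {\bf 177} (2000), 107--129.

\bibitem[GM1]{GM1} P.~Gorkin and R.~Mortini, Alling's conjecture on closed prime ideals in $H^\infty$, J. Funct. Anal. {\bf 148} (1997), 185--190.

\bibitem[GM2]{GM2} P.~Gorkin and R.~Mortini, Synthesis sets for $H^\infty+C$, Indiana Univ. Math. J. {\bf 49} (2000), 287--309.

\bibitem[H]{H} K.~Hoffman, Bounded analytic functions and Gleason parts, Ann. of Math. {\bf 86} (1967), 74--111.

\bibitem[I]{I} K.~Izuchi, Interpolating sequences in the maximal ideal space of $H^\infty$, J. Math. Soc. Japan {\bf 43} (1991), 721--731.

\bibitem[J]{J} P.~W.~Jones, $L^\infty$ estimates for the $\bar\partial$ problem in a half-plane, Acta Math. {\bf 150} (1983), 137--152.

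\bibitem[M]{M} R.~Mortini, Closed and prime ideals in the algebra of bounded analytic functions, Bull. Austral. Math. Soc. {\bf 35} (1987), 213--229.

\bibitem[R]{R} W.~Rudin, The closed ideals in an algebra of analytic functions, Canad. J. Math. {\bf 9} (1957), 426--434.

\bibitem[S1]{S1} D.~Su\'arez, Trivial Gleason parts and the topological stable rank of $H^\infty$, Amer. J. Math. {\bf 118} (1996), 879--904.

\bibitem[S2]{S2} D.~Su\'arez, Maximal Gleason parts for $H^\infty$, Michigan Math. J. {\bf 45} (1998), 55--72.

\bibitem[U]{U} A.~Uchiyama, Corona theorems for countably many functions and estimates for their solutions, preprint, 1980.

\end{thebibliography}

\end{document}
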